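\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\m}[1]{\mathbb{#1}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Tempered homogeneous spaces and coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

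\begin{abstract}
Let $G$ be a real reductive algebraic group and $H$ a unimodular algebraic
subgroup such that $\g h^\perp$ contains a regular element. We prove that
the coadjoint orbit of every representation in the support of $L^2(G/H)$
lies in the closure of $G\cdot\g h^\perp$, and meets $\g h^\perp$ when it
is regular. This prediction of the orbit method was known asymptotically.

It follows that {\it the restriction of a tempered representation to any
reductive subgroup is supported on the projection of its coadjoint orbit},
with a closure needed only at singular parameters.
\end{abstract}

\noindent
\textit{Key words} Homogeneous spaces, tempered representations, orbit
method, Plancherel measure, branching laws, character cycles

\medskip
\noindent
\textit{MSC (2020):}\enspace Primary 22E46; Secondary 43A85, 14F10.

{\footnotesize \tableofcontents}

\section{Introduction}

\subsection{Main results}

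Let $G=\bG(\m R)$, where $\bG$ is a connected reductive group over $\m R$.
Let $H$ be a unimodular algebraic subgroup, by which we mean a unimodular
open subgroup of $\bH(\m R)$ for an $\m R$-subgroup $\bH\subset\bG$.
We denote by $\g h^\perp\subset\g g^*$ the annihilator of $\g h$, and
consider the condition
\begin{equation}
\label{reg}
\text{$\g h^\perp$ contains a regular element of $\g g^*$.}
\end{equation}
For reductive $H$, this says that the generic stabilizer of $H$ in $G/H$
is virtually abelian \cite[Sect.~2.5]{BK4}. Benoist and Kobayashi proved
that \eqref{reg} implies the temperedness of $L^2(G/H)$, first for
reductive $H$ in \cite{BK3} and then in general in \cite{BK4}. Their
tables show that most reductive homogeneous spaces satisfy \eqref{reg}.

The next question is {\it which} tempered representations occur. Each
irreducible tempered representation $\pi$ has a semisimple coadjoint orbit
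$\Omega_\pi\subset\g g^*$, given by its Harish-Chandra parameter
(Section \ref{secorb}). We call $\pi$ {\it regular} if its infinitesimal
character is regular, that is, if $\Omega_\pi$ is regular. As explained in
\cite[Sect.~1.2]{BK4}, the orbit method predicts that the support of
$L^2(G/H)$ in the unitary dual is governed by $G\cdot\g h^\perp$, the
image of the moment map of $T^*(G/H)$. Our main theorem proves this
prediction.

\begin{theorem}
\label{thmain}
Let $H$ be a unimodular algebraic subgroup of $G$ satisfying \eqref{reg}.\\
{\rm (1)} For every $\pi\in\supp L^2(G/H)$ one has
$\Omega_\pi\subset\overline{G\cdot\g h^\perp}$.\\
{\rm (2)} If moreover $\pi$ is regular, then
$\Omega_\pi\cap\g h^\perp\neq\emptyset$.\\
{\rm (3)} The smallest closed cone containing all these orbits
$\Omega_\pi$ is $\overline{G\cdot\g h^\perp}$.
\end{theorem}

The subgroup $H$ need not be reductive or spherical. The multiplicities
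may be infinite, and the statement covers the continuous spectrum as well
as the discrete one.

For every reductive subgroup $H$, the space $(G\times H)/\Delta H$
satisfies \eqref{reg}. We therefore obtain the inclusion in Kirillov's
rules for restriction and induction, for an arbitrary reductive pair.

\begin{theorem}
\label{thres}
Let $H=\bH(\m R)$ with $\bH\subset\bG$ connected reductive, and let
$\operatorname{pr}\colon\g g^*\to\g h^*$ be the projection. Let $\pi$ and
$\tau$ be irreducible tempered representations of $G$ and $H$. Assume that
$\tau\in\supp(\pi|_H)$, or that $\pi\in\supp(\Ind_H^G\tau)$.
If $\pi$ and $\tau$ are regular, then
\[
\Omega_\tau\subset\operatorname{pr}(\Omega_\pi).
\]
In all cases, $\Omega_\pi\times\Omega_\tau$ lies in the closure of
$\{(\xi,\eta)\mid\eta\in\operatorname{pr}(G\cdot\xi)\}$.
\end{theorem}

We assume neither that $\pi|_H$ is admissible nor that
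$\operatorname{pr}$ is proper on $\Omega_\pi$. For instance, the theorem
applies to every tensor product of irreducible tempered representations.

For compact groups, such results come from the fact that highest weight
vectors can be multiplied. We prove the following substitute, which is the
heart of the paper.

\begin{theorem}[stretching]
\label{thstr}
Assume \eqref{reg}, and let $\pi\in\supp L^2(G/H)$. For infinitely many
integers $n\geq1$ there exists $\pi_n\in\supp L^2(G/H)$ with
$\Omega_{\pi_n}=n\,\Omega_\pi$.
\end{theorem}

Here is a consequence for the discrete spectrum. We write $\Xi$ for the
Harish-Chandra function of $G$.

\begin{cor}
\label{cords}
Assume \eqref{reg} and that $G$ is semisimple. The following are
equivalent:\\
$(i)$ some discrete series representation of $G$ embeds in $L^2(G/H)$;\\
$(ii)$ infinitely many of them do;\\
$(iii)$ $\g h^\perp$ contains a regular elliptic element.\\
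If $\Xi$ is integrable on $H$, these conditions are also equivalent to the
existence of an irreducible subrepresentation of $L^2(G/H)$.
\end{cor}

The last assertion answers \cite[Question~1]{HO} for these spaces.

\subsection{What has already been proven}

For exponential solvable groups, Kirillov's restriction rule is a theorem
of Fujiwara \cite{Fu}. For compact groups, the relation between spectrum
and moment map is due to Heckman \cite{Hec} and Guillemin--Sternberg
\cite{GS}; see Paradan--Vergne \cite{PV} for the $\rho$-shifted
parameters used here. Duflo--Heckman--Vergne \cite{DHV} related the
$K$-types of a discrete series to the projection of its orbit. The closest
result to Theorem \ref{thres} is that of Paradan \cite{Pa}. He treats
discrete series whose restriction to $H$ is admissible, and in that case
he also computes the multiplicities.

For general $H$ the known results are asymptotic. By
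Harris--He--\'Olafsson \cite{HHO} and Harris--Weich \cite{HW}, the
{\it asymptotic cone} of the orbits attached to $\supp L^2(G/H)$ is
$\overline{G\cdot\g h^\perp}$. Harris and Oshima \cite{HO} obtained a
version without \eqref{reg}, and deduced the implication
$(iii)\Rightarrow(ii)$ of Corollary \ref{cords} in that generality. An
asymptotic cone does not change when a bounded set is added, so these
theorems cannot exclude any given representation. We will combine them
with Theorem \ref{thstr}.

\subsection{Strategy of proof of Theorem \ref{thstr}}

The Plancherel measure of $G/H$ is the limit, as $s\to0$, of the integrals
over $H$ of tempered characters of $G$, damped by $\|h\|^{-2s}$. By the
theory of character cycles, these integrals are periods of a multivalued
algebraic form on the variety of triples $(g,h,B)$, where $B$ is a Borel
subgroup containing $gh$.

The main observation is that the temperedness of the {\it complexified}
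space $\bG(\m C)/\bH(\m C)$ forces this form, at infinitesimal character
zero, to have at most logarithmic poles. In Chapter \ref{secrec} we deduce
a recurrence which expresses the period with parameter $\lambda$ in terms
of those with parameters $\lambda+k\kappa$, $k\geq1$. When $\kappa$ is a
positive multiple of the real part of $\lambda$, the leading coefficient
does not vanish. Hence the measure at $\lambda$ vanishes as soon as it
vanishes further along the ray. This is carried out in
Chapter \ref{secstr}. The other results are deduced in
Chapter \ref{secapp}.

\subsection{Comments on the proof}

Character cycles are due to Kashiwara \cite{Ka2} and Schmid--Vilonen
\cite{SV}. Recurrences for integrals of complex powers go back to
Bernstein \cite{Be}. Reading their roots on a normal crossing divisor is
the method of Kashiwara \cite{Ka1} and Lichtin \cite{Li}, and the homotopy
in Section \ref{secderham} is the usual one for logarithmic de Rham
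complexes. When no damping is needed, our formula for the Plancherel
measure is that of \cite[Sect.~6.2]{SaV}.

The temperedness theorem of \cite{BK3} was obtained by a classification.
In Section \ref{secags} we give a short direct proof, which also settles
Conjectures 2.10 and 2.13 of \cite{BK3}.

We do not treat the spaces for which \eqref{reg} fails, and we do not
claim that every orbit meeting $\g h^\perp$ occurs; see
Section \ref{seccon}.

\section{Notations and preliminary results}

In this chapter we recall the tempered dual, and we draw from \eqref{reg}
the integrability properties needed later.

We fix an embedding $\bG\subset{\rm SL}_N$ over $\m R$ which is stable
under transposition, and set $K:=G\cap{\rm SO}(N)$. Let $\|g\|$ be the
Hilbert--Schmidt norm. The polynomial
\[
w(g):=\tr({}^tg\,g)
\]
satisfies $w(g)=\|g\|^2\geq1$ on $G$. Let $\mathcal H$ be the space of
left and right $K$-finite functions in $C_c^\infty(G)$. It is stable under
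the algebra $\mathcal D(\bG)$ of algebraic differential operators
on $\bG$.

\subsection{Tempered representations and their orbits}
\label{secorb}

Let $P=MAN_P$ be a cuspidal parabolic subgroup, $\sigma$ a discrete
series representation of $M$, and $\nu\in\g a^*$. We set
$I_{\sigma,\nu}:=\Ind_P^G(\sigma\otimes e^{i\nu})$. Let $i\xi_\sigma$,
with $\xi_\sigma\in\g m^*$ regular elliptic, be a Harish-Chandra parameter
of $\sigma$. Every irreducible tempered $\pi$ is a summand of some
$I_{\sigma,\nu}$, and $(M,\sigma,\nu)$ is unique up to conjugacy; see
\cite[Chap.~XIV]{Kn}. Viewing $(\g m\oplus\g a)^*$ as the space of
$A$-fixed vectors in $\g g^*$, we set
\[
\Omega_\pi:=G\cdot(\xi_\sigma+\nu).
\]
Let $W_\sigma$ be the stabilizer of $\sigma$ in $N_G(A)/MA$.

\begin{fact}[Harish-Chandra \cite{HC}; see also {\cite[Chap.~XIII]{Kn}}]
\label{factpl}
The Plancherel density $p_\sigma$ is real analytic on $\g a^*$ and has the
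form
\begin{equation}
\label{eqpl}
p_\sigma(\nu)=c_\sigma\prod_{\alpha>0}
|\langle\xi_\sigma+\nu,\alpha^\vee\rangle|
\prod_{\alpha>0\ {\rm real}}|f_\alpha(\nu)|.
\end{equation}
Here $c_\sigma>0$, and $f_\alpha(\nu)$ is $\tanh$ or $\coth$ of
$\frac\pi2\langle\nu,\alpha^\vee\rangle$. The choice depends on $\sigma$
only through the sign $\sigma(\alpha^\vee(-1))$. For $u\in\mathcal H$ and
$\psi\in C_c^\infty(\g a^*)$, the wave packet
\[
u_\psi(g):=\int_{\g a^*}\psi(\nu)
\tr\bigl(I_{\sigma,\nu}(u)I_{\sigma,\nu}(g^{-1})\bigr)p_\sigma(\nu)\,d\nu
\]
lies in the Schwartz space $\mathcal C(G)$. If $\psi$ is
$W_\sigma$-invariant, then $\pi(u_\psi)=\psi(\nu)\pi(u)$ for
$\pi\subset I_{\sigma,\nu}$, and $\pi(u_\psi)=0$ for the irreducible
tempered $\pi$ outside this series.
\end{fact}

Rossmann \cite{Ro} attaches to $\pi$ a finite union $\mathcal O_\pi$ of
regular orbits whose semisimple parts lie in $\Omega_\pi$. Thus
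$\Omega_\pi\subset\overline{\mathcal O_\pi}$, and
$\mathcal O_\pi=\Omega_\pi$ when $\pi$ is regular. The asymptotic cone
${\rm AC}(S)$ of $S\subset\g g^*$ consists of $0$ and of the $\xi$ such
that every open cone containing $\xi$ meets $S$ in an unbounded set.

\begin{fact}[{\cite[Thm.~1.2]{HHO}} and {\cite[Thm.~2.1]{HW}}]
\label{factac}
If $H$ is unimodular and $L^2(G/H)$ is tempered, then
\[
{\rm AC}\Bigl(\bigcup_{\pi\in\supp L^2(G/H)}\mathcal O_\pi\Bigr)
=\overline{G\cdot\g h^\perp}.
\]
\end{fact}

\subsection{Abelian generic stabilizer and the function $\rho_V$}
\label{secags}

For an $\g h$-module $V$ and $Y\in\g h$, let $\rho_V(Y)$ be half the sum
of the absolute values of the real parts of the eigenvalues of $Y$ in $V$.

\begin{proposition}
\label{proags}
Let $V$ be an orthogonal algebraic representation of a real or complex
reductive group with Lie algebra $\g h$. If the points of $V$ with abelian
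stabilizer in $\g h$ are dense, then $\rho_{\g h}\leq\rho_V$.
\end{proposition}

\begin{proof}
We complexify and pass to a compact form, as in \cite[Sect.~2.1]{BK3}.
So we may assume that $\g h$ is the Lie algebra of a compact connected
group and that $V$ is a real representation of this group. Now $\rho_V(Y)$
stands for half the sum of the moduli of the eigenvalues. We argue by
induction on $\dim\g h$.

We may assume that $V^{\g h}=0$. The kernel of the action is an abelian
ideal, hence central, so we may also assume that $V$ is faithful. There is
nothing to prove if $\g h$ is abelian. If $\g h=\g{su}(2)$, then
$V_{\m C}$ contains either $S^k\m C^2$ with $k\geq2$ or
$\m C^2\oplus\m C^2$, and the inequality is clear. Assume then that a
Cartan subalgebra $\g j$ has dimension at least $2$.

Suppose that $Y\in\g j$ is killed by a weight of $V$. Then $Yv=0$ for
some $v\neq0$, and $Y\in\g h_v\neq\g h$. Write
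$V=\g h/\g h_v\oplus V'$ as an $\g h_v$-module. By the slice theorem, the
generic stabilizers of $\g h_v$ in $V'$ are generic stabilizers of $\g h$
in $V$, so they are abelian. By induction,
$\rho_{\g h_v}(Y)\leq\rho_{V'}(Y)$. Adding $\rho_{\g h/\g h_v}(Y)$ gives
$\rho_{\g h}(Y)\leq\rho_V(Y)$.

The weights of $V$ span $\g j_{\m C}^*$. Hence the kernels of the nonzero
weights cut $\g j$ into pointed convex cones, and every extreme ray of
these cones is killed by a weight. On each cone, $\rho_V$ is linear and
$\rho_{\g h}$ is convex. The inequality therefore extends from the extreme
rays to the whole cone.
\end{proof}

Taking $V=\g g/\g h$ and using the criterion \cite[Thm.~4.1]{BK1}, one
recovers \cite[Thm.~1.1\,(2)]{BK3}.

\subsection{Temperedness and integrability}

From now on we assume \eqref{reg}.

\begin{lemma}
\label{lemint}
The representation $L^2(G/H)$ is tempered, and for $d$ large one has
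\[
\int_H\Xi(h)(1+\log\|h\|)^{-d}\,dh<\infty .
\]
The same holds for the pair $(\bG(\m C),\bH(\m C))$ and the
Harish-Chandra function $\Xi_{\m C}$ of $\bG(\m C)$.
\end{lemma}

\begin{proof}
For semisimple $\bG$, the temperedness over $\m C$ and over $\m R$ is
\cite[Thm.~1.2 and Cor.~1.3]{BK4}. In general, apply this to the derived
group of $\bG$ and to its intersection $H'$ with $H$. After inducing, one
finds that $L^2(G/H')$ is tempered. This representation weakly contains
$L^2(G/H)$, because $H/H'$ is abelian.

For $v\in C_c(G)$, set $v^H(gH):=\int_Hv(gh)\,dh$. Choose $v\geq0$
nonzero and $K$-biinvariant. By \cite{CHH}, the coefficient
$c(g):=\langle gv^H,v^H\rangle$ is $O(\Xi(g))$. Let
$f:=\Xi\,(1+\log\|\cdot\|)^{-d}$. For $d$ large,
\[
\int_Hv^**f*v=\int_Gfc<\infty .
\]
Translating $f$ on either side by elements of a compact set changes it by
a bounded factor. Hence $f=O(v^**f*v)$. The complex case is identical.
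\end{proof}

In particular, integration over $H$ is continuous on $\mathcal C(G)$.

\section{A recurrence for the periods of characters}
\label{secrec}

The aim of this chapter is Proposition \ref{prorec}. All varieties are
complex.

\subsection{Character cycles}

Let $\mathcal B$ be the variety of Borel subgroups of $\bG$, and
$\bT=B/[B,B]$ the universal Cartan group, with Lie algebra $\g t$. The
positive roots are the weights of $\g g_{\m C}/\g b$, and $\rho$ is their
half sum. The smooth variety
\[
\widetilde\bG:=\{(x,B)\in\bG\times\mathcal B\mid x\in B\}
\]
has a natural map $t\colon\widetilde\bG\to\bT$. Let $dx$ be a real
invariant form of top degree on $\bG$, and set
\[
\Delta(t):=\prod_{\alpha>0}(1-t^{-\alpha}),\qquad
\omega:=dx/\Delta(t).
\]
Up to a unit, $\Delta$ is the Jacobian of $\widetilde\bG\to\bG$. Hence
$\omega$ is a regular form on $\widetilde\bG$.

Let $\widetilde G^{rs}$ be the set of $(x,B)\in\widetilde\bG$ with $x$ a
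regular semisimple element of the real group $G$. We orient it by $dx$.
For $\lambda\in\g t^*$, a {\it $\lambda$-chain} is a function $\gamma$ on
$\widetilde G^{rs}$ which is locally a constant multiple of a branch of
$t^{\lambda-\rho}$. We set
\[
\Theta_\gamma(x):=\sum_{B\ni x}\gamma(x,B)/\Delta(t(x,B)).
\]
Such a $\gamma$ is a semialgebraic chain with coefficients in the local
system generated by $t^{\lambda-\rho}$. We call it a {\it $\lambda$-cycle}
if its Borel--Moore boundary in $\widetilde\bG$ is zero. Stokes' formula
then gives
\begin{equation}
\label{eqstokes}
\int_{\widetilde G^{rs}}d(\gamma\beta)=0
\end{equation}
for every compactly supported smooth form $\beta$ of degree $\dim G-1$ on
$\widetilde\bG$.

\begin{fact}[Schmid--Vilonen {\cite[(1.9) and (2.18)]{SV}}]
\label{factsv}
Let $\Theta$ be the character of an admissible representation of $G$ of
finite length, with regular infinitesimal character $\lambda$. Then
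$\Theta=\Theta_\gamma$ for a $\lambda$-cycle $\gamma$.
\end{fact}

For regular $\lambda$, a $\lambda$-chain $\gamma$ is determined by
$\Theta_\gamma$, since the Weyl group translates of $t^\lambda$ are
locally linearly independent.

One can cut $\widetilde G^{rs}$ into finitely many connected semialgebraic
pieces on which the arguments of the coordinates of $t$ vary by less than
$\pi$. It follows that $|\gamma|=O(\|x\|^C)$ for some $C$. Semialgebraic
sets have polynomial volume growth. Hence, for $u\in C_c^\infty(G)$ and
$\re s$ large, the period
\begin{align*}
J(\gamma,s,u)&:=\int_H\int_Gu(g)\,\Theta_\gamma(gh)\,w(h)^{-s}\,dg\,dh\\
&\phantom{:}=\int_{\widetilde G^{rs}\times H}
u(xh^{-1})\,w(h)^{-s}\,\gamma\;\omega\wedge dh
\end{align*}
converges absolutely. Here $dh$ is a real left invariant form of top
degree on $\bH$.

\begin{proposition}
\label{prorec}
Let $\kappa\in X^*(\bT)$ and $m\in\m Z$. There exist operators
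$Q_1,\dots,Q_{k_0}$ in $\mathcal D(\bG)$, depending polynomially on
$(\lambda,s)\in\g t^*\times\m C$, and a polynomial $b(\lambda,s)$, such
that
\begin{equation}
\label{eqrec}
b(\lambda,s)\,J(\gamma,s,u)=\sum_{k=1}^{k_0}
J\bigl(t^{k\kappa}\gamma,\;s+km,\;Q_k(\lambda,s)u\bigr)
\end{equation}
for all $\lambda$, all $\lambda$-cycles $\gamma$, all
$u\in C_c^\infty(G)$ and $\re s$ large. The polynomial $b$ is a product of
factors
\begin{equation}
\label{eqfac}
\langle\lambda,Y\rangle+as+d,\qquad\text{where}\quad
\langle\kappa,Y\rangle+am>0\quad\text{and}\quad d\geq0,
\end{equation}
with $Y\in X_*(\bT)$ and $a\in\m Z$.
\end{proposition}

The important point is the sign of $d$. It comes from the next lemma.

\subsection{Logarithmic poles}

We introduce the smooth variety
\[
Z:=\{(g,h,B)\in\bG\times\bH\times\mathcal B\mid gh\in B,\ w(h)\neq0\}.
\]
Setting $x=gh$ identifies $Z$ with an open subset of
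$\widetilde\bG\times\bH$ containing $\widetilde G^{rs}\times H$. It carries
the form $\eta:=\omega\wedge dh$ of top degree, and the invertible
functions $w=w(h)$ and $t^\chi$, for $\chi\in X^*(\bT)$.

Let $\overline Z$ be a smooth variety containing $Z$ as a dense open
subset, such that $g$ extends to a morphism $\overline Z\to\bG$. For a
prime divisor $E_i\subset\overline Z\setminus Z$, we define
$Y_i\in X_*(\bT)$ and $a_i,e_i\in\m Z$ by
\[
\langle\chi,Y_i\rangle=\ord_{E_i}(t^\chi),\qquad a_i=-\ord_{E_i}(w),\qquad
e_i=1+\ord_{E_i}(\eta).
\]

\begin{lemma}
\label{lemlog}
One has $e_i-\langle\rho,Y_i\rangle\geq0$.
\end{lemma}

\begin{proof}
Let $W$ be the Weyl group and $D(x):=\prod_\alpha(1-t^\alpha)$ the
discriminant, the product being over all roots. One has
$|D|=|t^\rho\Delta|^2$. The map $Z\to\bG\times\bH$ has degree $|W|$. It
sends the measure $|t^{-\rho}\eta|^2$ on $Z(\m C)$ to
$|W|\,|D(gh)|^{-1}$ times Haar measure.

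Now $|W|\,|D|^{-1}$ is the character of $L^2(\mathcal B(\m C))$, whose
spherical function is $\Xi_{\m C}$. Let $u\geq0$ be a test function on
$\bG(\m C)$, biinvariant under the maximal compact subgroup. It acts in
this representation by a multiple $c_u$ of the projection on the spherical
vector. Lemma \ref{lemint} then gives, for all $\varepsilon>0$,
\[
\int_{Z(\m C)}u(g)\,\|h\|^{-\varepsilon}\,|t^{-\rho}\eta|^2
=c_u\int_{\bH(\m C)}\Xi_{\m C}(h)\,\|h\|^{-\varepsilon}\,dh<\infty .
\]
Let $z$ be an equation of $E_i$ near a general point. Near this point, $g$
is bounded and $\|h\|=O(|z|^{-C})$ for some $C$. Hence
$|z|^{2(e_i-1-\langle\rho,Y_i\rangle)+C\varepsilon}$ is locally
integrable. This means that
$2(e_i-\langle\rho,Y_i\rangle)+C\varepsilon>0$. We let $\varepsilon$ tend
to $0$.
\end{proof}

\subsection{Proof of Proposition \ref{prorec}}
\label{secderham}

Set $\varphi:=t^\kappa w^{-m}$. By the theorems of Nagata and Hironaka, we
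may choose $\overline Z$ so that $E:=\overline Z\setminus Z=\bigcup E_i$
is a simple normal crossing divisor and $(g,\varphi)$ extends to a
{\it proper} morphism $\overline Z\to\bG\times\m A^1$. The divisor of
$\varphi$ is $\sum n_iE_i$, where
$n_i=\langle\kappa,Y_i\rangle+a_im\geq0$.

We treat $\zeta=(\lambda,s)$ as an indeterminate, and set
$\delta:=(\kappa,m)$ and $F:=t^{\lambda-\rho}w^{-s}$. Let $r:=\dim Z$.

\medskip
\noindent{\bf Step 1. The complex.}
Let $X_j$ be a basis of $\g g$, seen as left invariant vector fields. Let
$\vartheta_j$ be the pullbacks by $g$ of the dual forms, and
$U:=U(\g g_{\m C})$. On $\overline Z$ we consider the complex
\begin{gather*}
\mathcal L^p:=\Omega^p_{\overline Z}(\log E)\bigl(-\textstyle\sum e_iE_i\bigr)
\otimes_{\m C}U[\zeta],\\
\nabla(\beta\otimes Q):=\bigl(d\beta+\tfrac{dF}{F}\wedge\beta\bigr)\otimes Q
+\textstyle\sum_j(\vartheta_j\wedge\beta)\otimes X_jQ .
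\end{gather*}
This differential is the formal rule for differentiating
$F\cdot(Qu)(g)\cdot\beta$. Since
$\mathcal O_{\overline Z}\otimes U=
\mathcal O_{\overline Z}\otimes_{\mathcal O(\bG)}\mathcal D(\bG)$, the
algebra $\mathcal D(\bG)[\zeta]$ acts on $\mathcal L$ on the right, and
this action commutes with $\nabla$. So does the shift operator
\[
(S\beta)(\zeta):=\varphi\,\beta(\zeta+\delta).
\]
It is injective, its image is $\varphi\mathcal L$, and one has
$S\,q(\zeta)=q(\zeta+\delta)\,S$ for every polynomial $q$.

Let $R$ be the skew polynomial ring in $S$ over
$\mathcal D(\bG)^{op}[\zeta]$. The hypercohomology
$\mathcal N:=\m H^r(\overline Z,\mathcal L)$ for the Zariski topology is
an $R$-module. The global section $\eta\otimes1$ of $\mathcal L^r$ defines
a class $[\eta]\in\mathcal N$.

\medskip
\noindent{\bf Step 2. The module $\mathcal N$ is noetherian.}
Filter $R$ by giving degree $1$ to $\g g$ and to the coordinates of
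$\zeta$, and degree $0$ to $\mathcal O(\bG)$ and $S$. Then
\[
\operatorname{gr}R=\mathcal O(\bG\times\m A^1)\otimes
\operatorname{Sym}(\g g_{\m C})[\zeta].
\]
Let $F_k\mathcal L^p$ be the subsheaf of elements of degree at most $k+p$
in $U[\zeta]$. This filtration is preserved by $\nabla$, bounded below and
exhaustive. The complex $\operatorname{gr}\mathcal L$ consists of coherent
modules over
$\mathcal O_{\overline Z}\otimes\operatorname{Sym}(\g g_{\m C})[\zeta]$.
Its differential is linear over this ring, and $S$ acts on it by
$\varphi$. By properness, $\m H^r(\overline Z,\operatorname{gr}\mathcal L)$
is finitely generated over $\operatorname{gr}R$. So is its subquotient
$\operatorname{gr}\mathcal N$. Hence $\mathcal N$ is noetherian.

\medskip
\noindent{\bf Step 3. One has $b_0\mathcal N\subset S\mathcal N$,} where
\[
b_0(\zeta):=\prod_i\prod_{0\leq j<n_i}(\ell_i(\zeta)+j),\qquad
\ell_i(\zeta):=\langle\lambda,Y_i\rangle+a_is+e_i-\langle\rho,Y_i\rangle .
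\]
Indeed, $\mathcal N/S\mathcal N$ embeds in
$\m H^r(\overline Z,\mathcal L/\varphi\mathcal L)$. Let the divisor $E'$
grow from $0$ to $\sum n_iE_i$, one component at a time. This filters
$\mathcal L/\varphi\mathcal L$ by subcomplexes with successive quotients
$\mathcal L(-E')/\mathcal L(-E'-E_i)$. There is one quotient for each pair
$(i,j)$, where $j<n_i$ is the multiplicity of $E_i$ in $E'$.

Take local coordinates adapted to $E$, with $E_i=\{z=0\}$. Modulo $z$, the
logarithmic vector field $z\partial_z$ does not depend on the coordinates.
Contraction with it is therefore a well-defined operator $\iota$ on the
above quotient. On this quotient, the Lie derivative along $z\partial_z$
is multiplication by $e_i+j$. Moreover, modulo $z$, one has
\[
\iota(dF/F)=\langle\lambda-\rho,Y_i\rangle+a_is
\qquad\text{and}\qquad\iota(\vartheta_k)=0,
\]
the latter because the forms $\vartheta_k$ are regular. Cartan's formula
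gives $\iota\nabla+\nabla\iota=\ell_i+j$. Hence $\ell_i+j$ kills the
hypercohomology of this quotient, and $b_0$ kills that of
$\mathcal L/\varphi\mathcal L$.

\medskip
\noindent{\bf Step 4. A relation for $[\eta]$.}
Let $\mathcal N':=R[\eta]$. Since $SR=RS$, the sets
$\{y\in\mathcal N\mid S^ky\in\mathcal N'\}$ form an increasing sequence of
submodules. By Step 2 it is constant for $k\geq k_1$, say. Hence
$S^{k_1+1}\mathcal N\cap\mathcal N'\subset S\mathcal N'$. Set
\[
b(\zeta):=b_0(\zeta)\,b_0(\zeta+\delta)\cdots b_0(\zeta+k_1\delta).
\]
Since $\ell_i(\zeta+\delta)=\ell_i(\zeta)+n_i$, Lemma \ref{lemlog} shows
that the factors of $b$ have the form \eqref{eqfac}. Step 3 gives
$b\,\mathcal N\subset S^{k_1+1}\mathcal N$, so that
$b\,[\eta]\in S\mathcal N'$. In other words, for suitable
$Q_k\in\mathcal D(\bG)[\zeta]$, the section
\[
\Phi:=b\,\eta\otimes1-\sum_{k=1}^{k_0}(\varphi^k\eta\otimes1)\,Q_k
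\]
has zero class in $\mathcal N$.

\medskip
\noindent{\bf Step 5. Integration.}
Let $\mathbf C$ be a maximal torus of a Borel subgroup, and let $Z'\to Z$
be the pullback of $\bG/\mathbf C\to\mathcal B$. The variety $Z'$ is
closed in $\bG\times\{w\neq0\}\times\bG/\mathbf C$, so it is affine.
Therefore the pullback of $\Phi$ to $Z'$ is $\nabla$ of a global algebraic
section. The map $\bG/\mathbf C\to\mathcal B$ has a smooth real algebraic
section, given by an orbit of a compact form of $\bG$. Pulling back by
this section, we get
\[
\Phi=\nabla\bigl(\textstyle\sum_l\beta_l\otimes P_l\bigr)\quad\text{on $Z$},
\]
where $P_l\in U[\zeta]$ and the $\beta_l$ are smooth forms with
semialgebraic coefficients.

We now give $\zeta$ a value and restrict to $\widetilde G^{rs}\times H$,
where $g$ is real. By the definition of $\nabla$, one has
\[
\gamma w^{-s}\Bigl(b\,u(g)-\sum_k\varphi^k\,(Q_ku)(g)\Bigr)\eta
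=d\Bigl(\gamma w^{-s}\sum_l(P_lu)(g)\,\beta_l\Bigr).
\]
Apply \eqref{eqstokes} to the product of $\gamma$ with $H$, after
multiplying the form on the right by a smooth cutoff function of $w/T$.
The variable $g$ stays in a compact set, and $\gamma$, the $\beta_l$ and
the volume of the chain grow polynomially in $\|h\|$. So for $\re s$ large
the error term tends to $0$ as $T\to\infty$. The integral of the left-hand
side is therefore zero, which is \eqref{eqrec}. \qed

\section{Stretching the support of the Plancherel measure}
\label{secstr}

In this chapter we prove Theorem \ref{thstr}. We fix $P$ and $\sigma$ as
in Section \ref{secorb}, and study the $W_\sigma$-invariant set
\[
\Sigma_\sigma:=\{\nu\in\g a^*\mid
\text{some summand of $I_{\sigma,\nu}$ lies in $\supp L^2(G/H)$}\}.
\]

\subsection{The Plancherel measure as a boundary value}

\begin{lemma}
\label{lemclosed}
The set $\Sigma_\sigma$ is closed.
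\end{lemma}

\begin{proof}
Let $\nu_j\to\nu$, and let $\pi_j\subset I_{\sigma,\nu_j}$ lie in the
support. By Vogan's theorem \cite{Vo}, $\pi_j$ contains one of the
finitely many minimal $K$-types of this series. Hence, in the compact
picture and after extraction, there are unit vectors $v_j\in\pi_j$ which
converge to a unit vector $v$. The coefficients of $v_j$ converge to that
of $v$ uniformly on compact sets. So the subrepresentation of
$I_{\sigma,\nu}$ generated by $v$ is weakly contained in $L^2(G/H)$.
\end{proof}

For $u\in\mathcal H$ we set
\[
J_\sigma(\nu,s,u):=\int_H
\tr\bigl(I_{\sigma,\nu}(u)I_{\sigma,\nu}(h)\bigr)\,w(h)^{-s}\,dh .
\]
The $K$-finite coefficients of $I_{\sigma,\nu}$ are
$O(\Xi\,w^{C|\im\nu|})$, locally uniformly in $\nu\in\g a_{\m C}^*$, for a
constant $C$ depending only on $G$. By Lemma \ref{lemint}, the function
$J_\sigma$ is holomorphic in the domain $\re s>C|\im\nu|$. For
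$\psi\in C_c^\infty(\g a^*)$, Fact \ref{factpl} and dominated convergence
give
\begin{equation}
\label{eqmu}
\mu_{\sigma,u}(\psi):=\lim_{s\to0^+}\int_{\g a^*}
\psi(\nu)\,J_\sigma(\nu,s,u)\,p_\sigma(\nu)\,d\nu=\int_Hu_\psi(h)\,dh .
\end{equation}
This defines a $W_\sigma$-invariant distribution $\mu_{\sigma,u}$ on
$\g a^*$.

\begin{lemma}
\label{lemsupp}
The set $\Sigma_\sigma$ is the closure of
$\bigcup_{u\in\mathcal H}\supp\mu_{\sigma,u}$.
\end{lemma}

\begin{proof}
Let $\Pi:=L^2(G/H)$, and let $\psi$ be $W_\sigma$-invariant. Let $z_\psi$
be the operator which, in the disintegration of $\Pi$, acts by $\psi(\nu)$
on the summands of $I_{\sigma,\nu}$ and by $0$ on the other series. By
Fact \ref{factpl} one has $\Pi(u_\psi)=z_\psi\Pi(u)$. Hence $z_\psi=0$ if
and only if $\pi(u_\psi)=0$ for all $u$ and all $\pi\in\supp\Pi$. This
holds if and only if $\psi$ vanishes on $\Sigma_\sigma$.

For $e\in C_c^\infty(G)$ one has
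$\langle\Pi(f)e^H,e^H\rangle=\int_He^**f*e$. This is clear for
$f\in C_c^\infty(G)$, and extends to $f\in\mathcal C(G)$ by continuity.
Letting $e$ run through an approximate identity, we get
\[
\mu_{\sigma,u}(\psi)=\lim_e\,\langle z_\psi\Pi(u)e^H,e^H\rangle .
\]
In particular, for $v\in\mathcal H$,
\begin{equation}
\label{eqspec}
\mu_{\sigma,v^**v}(\psi)=\langle z_\psi v^H,v^H\rangle .
\end{equation}
The vectors $v^H$ are dense in $\Pi$. So $z_\psi=0$ if and only if
$\mu_{\sigma,u}(\psi)=0$ for all $u$. We conclude with
Lemma \ref{lemclosed}.
\end{proof}

\subsection{The cycles of the induced characters}

Write $MA=\bL(\m R)$, and identify the universal Cartan group of $\bL$
with $\bT$ by means of $P$. Then $\g a^*\subset X^*(\bT)\otimes\m R$ is
spanned by the characters of $\bL$ which are defined over $\m R$. Let
$\lambda_\sigma\in\g t^*$ be the infinitesimal character of
$\sigma\otimes1$, chosen dominant for $\bL$. It is regular for $\bL$,
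belongs to $X^*(\bT)\otimes\m Q$, and vanishes on $\g a$. We fix an integer
$n_0\geq1$ such that
\[
\kappa:=n_0\lambda_\sigma\in X^*(\bT).
\]

For $k\geq0$, let $\sigma_k$ be the translate of $\sigma$ from
$\lambda_\sigma$ to $\lambda_\sigma+k\kappa$. By the translation principle
(\cite{Zu}, \cite[Chap.~VII]{KV}), this is a discrete series representation
of $M$ with
\begin{equation}
\label{eqxi}
\xi_{\sigma_k}=(1+kn_0)\,\xi_\sigma .
\end{equation}
Moreover, if $\gamma^L$ is the $\lambda_\sigma$-chain of the character of
$\sigma\otimes1$ on $MA$, then $t^{k\kappa}\gamma^L$ is the chain of
$\sigma_k\otimes1$.

Let $\Delta_P(t)$ be the product of the $1-t^{-\alpha}$ over the positive
roots $\alpha$ which are not roots of $\bL$, and $\rho_P$ the half sum of
these roots. The induced character formula reads
\[
\Theta_{I_{\sigma,\nu}}(x)=\sum_{P'\ni x}\Theta_{\sigma\otimes1}(x_{P'})\,
|t|^{i\nu-\rho_P}\,|\Delta_P(t)|^{-1}.
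\]
Here $P'$ runs over the $G$-conjugates of $P$ containing $x$, the element
$x_{P'}$ is the image of $x$ in the Levi quotient, and $t=t(x,B)$ for any
Borel subgroup with $x\in B\subset P'_{\m C}$. For such $B$, the number
$\Delta_P(t)$ is real, and so is $t^\chi$ for every character $\chi$ of
$\bL$ defined over $\m R$. Hence the character of $I_{\sigma,\nu}$ is given
by the $(\lambda_\sigma+i\nu)$-chain
\[
\gamma_{\sigma,\nu}=\gamma^L\cdot\operatorname{sgn}\Delta_P(t)\cdot
|t|^{i\nu-\rho_P},
\]
extended by zero to the other pairs $(x,B)$. We read off that
\[
\gamma_{\sigma_k,\nu}=t^{k\kappa}\gamma_{\sigma,\nu}
\qquad\text{and}\qquad
J_\sigma(\nu,s,u)=J(\gamma_{\sigma,\nu},s,u).
\]

For $\nu$ in a dense open subset of $\g a^*$, the parameter
$\lambda:=\lambda_\sigma+i\nu$ is regular. Then $\gamma_{\sigma,\nu}$ is a
cycle by Fact \ref{factsv}. Applying Proposition \ref{prorec} first to
$(\kappa,0)$ and then to $(0,1)$, we obtain
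\begin{align}
\label{eqr1}
b(\lambda,s)\,J_\sigma(\nu,s,u)
&=\sum_{k=1}^{k_0}J_{\sigma_k}(\nu,s,Q_k(\lambda,s)u),\\
\label{eqr2}
b'(\lambda,s)\,J_\sigma(\nu,s,u)
&=\sum_{k=1}^{k'_0}J_\sigma(\nu,s+k,Q'_k(\lambda,s)u).
\end{align}
By analytic continuation, both identities hold for $\re s>C|\im\nu|$.

\subsection{Stretching the discrete parameter}

\begin{proposition}
\label{prodis}
Every $\nu\in\Sigma_\sigma$ belongs to $\Sigma_{\sigma_k}$ for infinitely
many $k$.
\end{proposition}

\begin{proof}
We first check on \eqref{eqpl} that $p_\sigma/p_{\sigma_k}$ extends to a
smooth function on $\g a^*$. The factors $f_\alpha$ are the same for
$\sigma$ and $\sigma_k$, because $\kappa$ vanishes on the real coroots.
The factors $|\langle\lambda_\sigma+i\nu,\alpha^\vee\rangle|$ with
$\langle\lambda_\sigma,\alpha^\vee\rangle=0$ are also the same. The
remaining factors never vanish for real $\nu$.

We multiply \eqref{eqr1} by $p_\sigma$ and let $s$ tend to $0$. This
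expresses
\[
b(\lambda_\sigma+i\nu,0)\,\mu_{\sigma,u}
\]
as a finite combination, with smooth coefficients, of distributions
$\mu_{\sigma_k,u'}$ with $1\leq k\leq k_0$ and $u'\in\mathcal H$. By
\eqref{eqfac}, each factor of $b(\lambda_\sigma+i\nu,0)$ has real part
\[
\langle\lambda_\sigma,Y\rangle+d=\tfrac1{n_0}\langle\kappa,Y\rangle+d>0 .
\]
So $b(\lambda_\sigma+i\nu,0)$ has no real zero. Lemma \ref{lemsupp} gives
\[
\Sigma_\sigma\subset\Sigma_{\sigma_1}\cup\dots\cup\Sigma_{\sigma_{k_0}}.
\]
The same argument applies to each $\sigma_j$, with the same $\kappa$. We
conclude by iteration.
\end{proof}

\subsection{Stretching the continuous parameter}

\begin{proposition}
\label{procon}
The set $\Sigma_\sigma$ is stable under multiplication by positive
scalars.
\end{proposition}

We will use an elementary lemma.

\begin{lemma}
\label{lembv}
Let $Y_1,\dots,Y_k$ be linear forms on a real vector space $V$, and set
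$\ell_j:=s+iY_j$. Then $s^k/(\ell_1\cdots\ell_k)$ extends to a $C^\infty$
function of $s\in[0,\infty)$ with values in the distributions on $V$.
\end{lemma}

\begin{proof}
If $s=\sum c_j\ell_j$ for some constants $c_j$, then
\[
\frac{s^k}{\prod_l\ell_l}=\sum_jc_j\,\frac{s^{k-1}}{\prod_{l\neq j}\ell_l},
\]
and we argue by induction on $k$. Otherwise there is $y\in V$ with
$Y_j(y)=1$ for all $j$. Then $1/\prod\ell_j$ is the function
$v\mapsto f(v-isy)$, where $f=1/\prod(iY_j)$. The function $f$ is
holomorphic with polynomial growth in a wedge around the direction $-iy$,
so it has a distribution boundary value. The derivatives in $s$ are
derivatives in $v$ along $-iy$, so they have limits as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{procon}]
Let $\nu_0\notin\Sigma_\sigma$ be nonzero, and let $I\subset(0,\infty)$ be
a compact interval containing $1$. We show that $I\nu_0$ does not meet
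$\Sigma_\sigma$. Write $\nu=y\nu_0+\nu'$, with $y\in\m R$ and $\nu'$ in a
complement $V$ of $\m R\nu_0$.

The right-hand side of \eqref{eqr2} is holomorphic for
$\re s>C|\im\nu|-1$. Up to positive constants, the factors of $b'$ are of
the form $s+i\langle\nu,Y\rangle+c$ with $c$ real. Such a factor has no
zero on $I\nu_0\times\{0\}$, unless $c=\langle\nu_0,Y\rangle=0$. Hence, on
a neighborhood of $I\nu_0\times\{0\}$ which does not depend on $u$, one has
\[
p_\sigma(\nu)J_\sigma(\nu,s,u)=
\frac{\Psi_u(y,\nu',s)}{\prod_{j=1}^k(s+i\langle\nu',Y_j\rangle)}
\qquad(s>0),
\]
where $\Psi_u$ is real analytic in all variables, including at $s=0$.

By Lemma \ref{lembv}, the distribution $s^kp_\sigma J_\sigma$ is a smooth
function of $s\geq0$. By \eqref{eqmu}, its Taylor coefficient of order $k$
at $s=0$ is $\mu_{\sigma,u}$. Thus, near $I\nu_0$, the distribution
$\mu_{\sigma,u}$ is a finite sum of products of an analytic function of
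$(y,\nu')$ by a distribution in $\nu'$ alone.

Pair it with a test function of $\nu'$ supported in a small neighborhood
$V_0$ of $0$. The result is an analytic function of $y$ near $I$. Since
$\nu_0\notin\Sigma_\sigma$, we can choose $V_0$, independently of $u$, so
that this function vanishes near $y=1$. It then vanishes identically. So
all the $\mu_{\sigma,u}$ vanish on a fixed neighborhood of $I\nu_0$, and
Lemma \ref{lemsupp} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thstr}]
By Lemma \ref{lemint}, $\pi$ is tempered. So it is a summand of some
$I_{\sigma,\nu}$, and $\nu\in\Sigma_\sigma$. By Propositions \ref{prodis}
and \ref{procon}, one has $(1+kn_0)\nu\in\Sigma_{\sigma_k}$ for infinitely
many $k$. By \eqref{eqxi}, the corresponding orbit is
$(1+kn_0)\,\Omega_\pi$.
\end{proof}

\section{Coadjoint orbits}
\label{secapp}

In this chapter we deduce Theorems \ref{thmain} and \ref{thres} and
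Corollary \ref{cords}. We end with examples which show the limits of these
statements.

\subsection{Regular orbits in the closure of the moment image}

\begin{lemma}
\label{lemreg}
Let $\g h$ be an algebraic subalgebra of $\g g$. Every regular semisimple
element $\xi$ of $\overline{G\cdot\g h^\perp}$ belongs to
$G\cdot\g h^\perp$.
\end{lemma}

\begin{proof}
We identify $\g g^*$ with $\g g$ by an invariant form. There are
conjugates $\g h_n$ of $\g h$ and elements $\xi_n\in\g h_n^\perp$ which
tend to $\xi$. After extraction, $\g h_n$ tends to a subalgebra
$\g h_\infty$ orthogonal to $\xi$. Let $\g c$ be the Cartan subalgebra
which centralizes $\xi$, and $\g s:=\g c\cap\g h_\infty$. Choose
$Y\in\g s$ on which no rational weight of $\g c_{\m C}$ vanishes, except
those vanishing on $\g s$. Then every algebraic subalgebra containing $Y$
contains $\g s$, and $Y$ and $\g s$ have the same centralizer $\g l$.

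We first arrange that $\g s\subset\g h_n$ for $n$ large. Take
$Y_n\in\g h_n$ tending to $Y$. The action map $G\times\g l\to\g g$ is a
submersion at $(1,Y)$. After conjugating $\g h_n$ by elements tending to
$1$, we may thus assume that $Y_n\in\g l$. For $n$ large, the semisimple
part $Y'_n\in\g h_n$ of $Y_n$ has its centralizer inside $\g l$.

Let $\g j_n\subset(\g h_n)_{\m C}$ be the Lie algebra of a maximal torus,
with $Y'_n\in\g j_n$. Then $\g j_n\subset\g l_{\m C}$, so an inner
automorphism $l_n$ of $\g l_{\m C}$ sends $\g j_n$ into $\g c_{\m C}$. The
subspaces $l_n\g j_n$ of $\g c_{\m C}$ are conjugate under $\bG$, hence
under the Weyl group. So only finitely many of them are distinct. Since
$Y$ is central in $\g l$, the elements $l_nY'_n$ tend to $Y$. Therefore
$Y\in l_n\g j_n$ for $n$ large. As $l_n$ fixes $Y$, we get $Y\in\g h_n$,
and so $\g s\subset\g h_n$.

One now has $\g h_n=(\g h_n\cap\g l)\oplus[Y,\g h_n]$. The second summand
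is orthogonal to $\g l$, and the first tends to $\g h_\infty\cap\g l$. Let
$Z_1,\dots,Z_q$ be a basis of a complement of $\g s$ in
$\g h_\infty\cap\g l$, and choose $Z_{j,n}\in\g h_n\cap\g l$ tending to
$Z_j$. Let $L$ be the connected subgroup with Lie algebra $\g l$. The map
\[
L\to\m R^q,\qquad l\mapsto(\langle l\xi,Z_j\rangle)_j
\]
vanishes at $1$. It is a submersion there, because no nonzero combination
of the $Z_j$ commutes with $\xi$. For $n$ large, the nearby map defined by
the $Z_{j,n}$ therefore has a zero $l$. The element $l\xi\in\g l$ is also
orthogonal to $\g s$, since $L$ centralizes $\g s$. Hence
$l\xi\in\g h_n^\perp$.
\end{proof}

\subsection{Homogeneous spaces}

\begin{proof}[Proof of Theorem \ref{thmain}]
(1) Let $\xi\in\Omega_\pi$. By Theorem \ref{thstr}, one has
$n\xi\in\overline{\mathcal O_{\pi_n}}$ for infinitely many $n$, with
$\pi_n\in\supp L^2(G/H)$. Hence $\xi$ lies in the asymptotic cone of
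Fact \ref{factac}.

(2) This follows from (1) and Lemma \ref{lemreg}.

(3) Since $H$ is unimodular, the generic elements of $\g h^\perp$ are
semisimple, by a theorem of Knop \cite{Kno}; see \cite[Thm.~1.1]{HO}. By
\eqref{reg}, the regular semisimple elements are thus dense in
$\g h^\perp$. Let $\xi$ be one of them. By Fact \ref{factac}, it is a limit
of positive multiples of elements $\xi_j\in\mathcal O_{\pi_j}$, with
$\pi_j$ in the support. For $j$ large, $\xi_j$ is semisimple, so it lies
in $\Omega_{\pi_j}$. Together with (1), this proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cords}]
The discrete series of $G$ are the $\pi$ for which $\Omega_\pi$ is regular
elliptic. They are isolated in the tempered dual, so they embed in
$L^2(G/H)$ as soon as they lie in its support. Hence
$(i)\Rightarrow(iii)$ is Theorem \ref{thmain}\,(2). The implication
$(iii)\Rightarrow(ii)$ follows from Fact \ref{factac}, because the regular
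elliptic elements form an open cone. The implication
$(ii)\Rightarrow(i)$ is trivial.

If $\Xi$ is integrable on $H$, then $\mu_{\sigma,u}$ is the continuous
function $p_\sigma J_\sigma(\cdot,0,u)$. When $\g a\neq0$, the spectral
measures \eqref{eqspec} therefore have no atoms. So every irreducible
subrepresentation of $L^2(G/H)$ is a discrete series of $G$, as observed
by Maeda and Oshima \cite{MO} for reductive $H$.
\end{proof}

\subsection{Restriction and induction}

\begin{proof}[Proof of Theorem \ref{thres}]
We apply Theorem \ref{thmain} to the diagonal subgroup $\Delta H$ of
$G\times H$. The annihilator of its Lie algebra is
$\{(\xi,-\operatorname{pr}\xi)\}$. It contains regular elements, because
$\operatorname{pr}$ is surjective. Its saturation under $G\times H$ is
$\{(\xi,-\eta)\mid\eta\in\operatorname{pr}(G\cdot\xi)\}$. The orbit of
$\pi\boxtimes\overline\tau$ is $\Omega_\pi\times(-\Omega_\tau)$. So it
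suffices to show that $\pi\boxtimes\overline\tau$ is weakly contained in
$L^2((G\times H)/\Delta H)=L^2(G)$. We write $\prec$ for weak containment.

Since $\pi$ lies in the support of the Plancherel measure of $G$, one has
$\pi\boxtimes\overline\pi\prec L^2(G)$ for the group $G\times G$. If
$\tau\prec\pi|_H$, restriction to $G\times H$ gives
$\pi\boxtimes\overline\tau\prec L^2(G)$. Likewise one has
$\tau\boxtimes\overline\tau\prec L^2(H)$. If $\pi\prec\Ind_H^G\tau$, then
\[
\pi\boxtimes\overline\tau\;\prec\;
\Ind_{H\times H}^{G\times H}(\tau\boxtimes\overline\tau)\;\prec\;
\Ind_{H\times H}^{G\times H}L^2(H)=L^2(G).\qedhere
\]
\end{proof}

The following example shows the precision of Theorem \ref{thres} in a case
where the answer is known.

\begin{example}
Let $G={\rm U}(p,q)$, and let $H={\rm U}(p-1,q)$ be the stabilizer of a
unit vector $v$. Let $\pi$ and $\tau\subset\pi|_H$ be discrete series, with
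Harish-Chandra parameters $(a_j)$ and $(b_k)$. Let $\epsilon_j=\pm1$ be the
sign of the Hermitian form on the eigenline of $a_j$; these signs specify
$\pi$ within its $L$-packet. By Theorem \ref{thres}, some self-adjoint
operator with these eigenvalues and signs has a compression to $v^\perp$
with eigenvalues $b_k$. Writing $v=(v_j)$ in an orthonormal eigenbasis,
one has
\[
\frac{\prod_k(z-b_k)}{\prod_j(z-a_j)}=\sum_j\frac{\epsilon_j|v_j|^2}{z-a_j}.
\]
Since $a_j-b_k\in\frac12+\m Z$, taking residues shows that $\epsilon_j$ is
the sign of $\prod_k(a_j-b_k)/\prod_{l\neq j}(a_j-a_l)$. This is the
necessary condition on $\pi$ in the Gan--Gross--Prasad conjecture for
discrete series, proved by He \cite{He}.
\end{example}

\subsection{About the converse of Theorem \ref{thmain}}
\label{seccon}

(1) An orbit which meets $\g h^\perp$ need not occur. For
${\rm SU}(3)/{\rm SO}(3)$, every orbit meets $\g h^\perp$, but only the
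even highest weights occur. This is why Theorem \ref{thmain}\,(3) is
stated up to scaling.

(2) The closure is needed at singular parameters. For ${\rm SL}(2,\m R)$,
a limit of holomorphic discrete series has orbit $\{0\}$. Its tensor
product with a holomorphic discrete series nevertheless contains
infinitely many discrete series.

(3) Condition \eqref{reg} cannot be weakened to the temperedness of
$L^2(G/H)$. If $G$ is not quasisplit, then $L^2(G/K)$ is tempered and its
support contains regular representations, while $\g k^\perp$ contains no
regular element. Without \eqref{reg} one has to use the singular orbits
and shifted parameters of \cite{HO}. Lemma \ref{lemlog} is then no longer
available, and we leave that case open.

\end{document}
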